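\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cmax}{C_{\text{max}}}
\newcommand{\Arm}{\mathcal{A}}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Cluster-size asymptotics, pattern densities and maximal clusters for
subcritical percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study large clusters in nearest-neighbour bond percolation on $\Z^d$, for
$d$ above an absolute constant. For every $p<p_c$ we prove that the cluster of
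the origin has $n$ sites with probability asymptotic to $A n^{-3/2}\mu^n$, and
that the root-mean-square radius of such a cluster is of order $n^{1/4}$. We
also show that every local pattern occurs on it with a deterministic density.
This settles, for high-dimensional bond percolation, two conjectures recorded
by van der Hofstad and Kager, and it identifies the constants in the Gumbel
law for the largest cluster in a box. The proofs combine a lace expansion in a
negative magnetic field with a Tauberian argument that uses the ratio limit
theorem.
\end{abstract}

\section{Introduction and main results}
\label{sec:intro}

We consider bond percolation on $\Z^d$, in which the nearest-neighbour edges
are open independently with probability~$p$. We write $\Prob$ for its law and
$p_c$ for the critical point. The open cluster of a site~$x$ is regarded as a
graph and denoted by $C(x)$. We put $C=C(0)$, write $|C|$ for its number of
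sites, and set
\[
  c_n=\Prob(|C|=n),\qquad \Prob_n=\Prob(\,\cdot\mid |C|=n).
\]
Expectation under $\Prob_n$ is written $\E_n$.

Throughout the paper $0<p<p_c$. The cluster-size distribution then has an
exponential tail, in the sense that
\begin{equation}
\label{eq:mu}
  \mu=\lim_{n\to\infty}c_n^{1/n}\quad\text{exists and lies in }(0,1);
\end{equation}
see \cite{KS78} and \cite[Theorem~6.78]{Grim99}. Madras~\cite{Madr99} used a
pattern theorem to improve this to the \emph{ratio limit theorem}
\begin{equation}
\label{eq:ratio}
  \lim_{n\to\infty}c_{n+1}/c_n=\mu .
\end{equation}
Van der Hofstad and Kager~\cite{HK08} extended \eqref{eq:ratio} to a class of
Markov random fields, by showing that the ratio between the numbers of
occurrences of two patterns on a large cluster is concentrated. They recorded
two conjectures which their method leaves open. The first is the classical
prediction that
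\begin{equation}
\label{eq:conj}
  \Prob(|C|\ge n)\sim A\,n^{\theta}\mu^n
\end{equation}
for some $A>0$ and an exponent $\theta$ that depends only on the dimension.
The second is that the number of occurrences of a single pattern obeys a law
of large numbers.

We prove both conjectures for bond percolation in high dimensions, in the
whole subcritical phase. Our method needs $d$ to be large, and we have not
tried to optimise the threshold. In low dimensions both conjectures remain
open.

\subsection{The c\,luster-size distribution}

\begin{theorem}[Cluster-size asymptotics]
\label{thm:size}
There is a $d_0$ such that for every $d\ge d_0$ and every $0<p<p_c$ there
exist $A_p,\Delta_p\in(0,\infty)$ for which, as $n\to\infty$,
\begin{equation}
\label{eq:main}
  \Prob(|C|=n)\sim A_p\,n^{-3/2}\mu^n,
  \qquad
  \E_n\Bigl[\frac1n\sum_{x\in C}|x|^2\Bigr]\sim\Delta_p\,n^{1/2}.
\end{equation}
Moreover, $2dp\sqrt{2\pi}\,A_p\to1$ and $\Delta_p\to\sqrt{\pi/2}$ as
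$d\to\infty$, uniformly in~$p$.
\end{theorem}

In particular, \eqref{eq:conj} holds with $\theta=-3/2$ and
$A=A_p/(1-\mu)$. To our knowledge, \eqref{eq:conj} was not known for any
$d\ge2$ and any $p<p_c$. Large subcritical clusters are expected to behave
like branched polymers. For these the exponents in \eqref{eq:main} are
predicted when $d>8$, and different ones when $d<8$ \cite{LI79,PS81}.

The closest earlier results are due to Hara and Slade. In high dimensions,
they found the square-root singularity of the susceptibility for uniformly
weighted lattice trees and animals~\cite{HS90b}, and the analogue of
\eqref{eq:main} for lattice trees~\cite{HS92}. They also proved that $c_n$ is
asymptotic to a multiple of $n^{-3/2}$ at $p=p_c$~\cite{HS00}. Near-critical
estimates such as those of~\cite{Hut22} determine $\log\mu$ up to a constant
factor, so they do not see the prefactor at a fixed~$p$.

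Neither approach of Hara and Slade applies directly when $p<p_c$. One has to
weight the cluster by $\lambda^{|C|}$ with $\lambda>1$. This is a magnetic
field of the wrong sign, and it has no interpretation in terms of ghost sites.
Viewed as a model of animals, on the other hand, percolation is not purely
repulsive: two parts of a cluster attract each other when they share closed
boundary edges.

\subsection{A law of large numbers for patterns}

\begin{definition}[Pattern]
Let $Q\subset\Z^d$ be a finite cube containing the origin. A
\emph{pattern}~$P$ prescribes the states of the edges with both endpoints
in~$Q$. It \emph{occurs at~$x$} if the configuration in $x+Q$ is the translate
of~$P$. We write $N_P$ for the number of sites $x\in C$ at which $P$ occurs.
\end{definition}

\begin{theorem}[Law of large numbers for patterns]
\label{thm:lln}
Let $d\ge d_0$ and $0<p<p_c$. For every pattern~$P$ there is a constant
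$\rho_P$ such that
\[
  \lim_{n\to\infty}\E_n\bigl[(N_P/n-\rho_P)^2\bigr]=0 .
\]
\end{theorem}

By translation invariance, $\Prob_n(P\text{ occurs at }0)=\E_n[N_P]/n$. Hence
Theorem~\ref{thm:lln} also shows that $\Prob_n$ converges weakly. The limit is
a subcritical counterpart of the incipient infinite cluster. At $p=p_c$, a law
of large numbers for patterns in high dimensions was recently obtained by
Cabezas, Croydon and Fribergh~\cite{CCF26}, building on~\cite{BH26}.

\paragraph{Remark.}
The patterns in~\cite{HK08} are surrounded by the cluster, and a formula is
conjectured there for their densities. Its bond version follows from the two
theorems above. Let $0$ be a corner of~$Q$, and consider patterns in which all
edges on the boundary of~$Q$ are open. Let $\Prob(P)$ be the probability that
$P$ occurs at~$0$, and let $m_P$ be the number of interior sites that $P$
joins to the boundary. Then
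$\Prob(P\text{ occurs at }0,\,|C|=n)=\Prob(P)\psi(n-m_P)$ for a
function~$\psi$ not depending on~$P$. Therefore
\[
  \rho_P=\rho\,\mu^{-m_P}\Prob(P),\qquad \rho=\lim_{n\to\infty}\psi(n)/c_n .
\]
To see that $\rho>0$, open all edges in~$Q$ and close all edges from $Q$ to
the complement of $C\cup Q$. This has bounded cost and adds at most $|Q|$
sites to~$C$.

\subsection{Consequences for maximal clusters}

Let $\Lambda_n=[-n,n]^d\cap\Z^d$ and $|\Cmax|=\max_{x\in\Lambda_n}|C(x)|$.
Gumbel laws for $|\Cmax|$ were established in \cite{HR06,HK08}, with a
centring sequence and amplitudes that are only defined implicitly.
Theorem~\ref{thm:size} identifies them. Put $\xi=1/\log(1/\mu)$ and
\[
  u_n=\xi\bigl(d\log n-\tfrac52\log\log n\bigr),\qquad
  b_p=\frac{2^dA_p\,\mu}{(1-\mu)(d\xi)^{5/2}} .
\]

\begin{corollary}[Explicit Gumbel law]
\label{cor:gumbel}
Let $d\ge d_0$ and $0<p<p_c$. Then, uniformly in integers~$k$, as
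$n\to\infty$,
\[
  \Prob(|\Cmax|\le k)=\exp\bigl(-b_p\,\mu^{k-u_n}\bigr)+o(1).
\]
\end{corollary}

\subsection{Further notation used in the proofs}
\label{ssec:notation}

We write $\lambda_c=1/\mu>1$, $\delta(x)=\one\{x=0\}$ and
$D(x)=\frac1{2d}\one\{|x|=1\}$. Convolution on $\Z^d$ is denoted by~$*$. Norms
$\|\hat f\|_q$ of Fourier transforms refer to the uniform probability measure
on $[-\pi,\pi]^d$.

An \emph{animal}~$B$ is a finite connected subgraph of $\Z^d$, and $|B|$ is
its number of sites. For a finite set $S$ of sites, $\Prob^S$ denotes
percolation on the lattice with the sites of~$S$ deleted. If an animal is used
in place of~$S$, we mean its set of sites. With a formal variable~$z$, define
\[
  w^S(B)=z^{|B|-1}\,\Prob^S(B\text{ is a cluster}),\qquad
  \alpha=\frac{2dp}{1-p}\,z,
\]
so that $w^S(B)=0$ if $B$ meets~$S$. The two-point functions are
\[
  G^S(u,x)=\sum_{B\ni u,x}w^S(B),\qquad
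  \bar G^S(v,x)=\delta(x-v)+\alpha\sum_uD(u-v)G^S(u,x).
\]
We omit $S$ when it is empty, and abbreviate $G(0,x)$ and $\bar G(0,x)$ to
$G(x)$ and $\bar G(x)$. Finally, let
\begin{equation}
\label{eq:X}
  \chi=\sum_xG(x),\qquad
  X=\sum_x\bar G(x)=1+\alpha\chi=1+\frac{2dp}{1-p}\sum_{n\ge1}nc_nz^n .
\end{equation}
These two series have radius of convergence~$\lambda_c$.

For a power series $f=\sum f_nz^n$ we write $|f|=\sum|f_n|z^n$ and
$\partial f=zf'$. For series with non-negative coefficients, we write
\[
  f\preceq g\quad\text{if}\quad
  \sum_{k\ge n}f_k\le\sum_{k\ge n}g_k\ \text{ for all }n\ge0 .
\]
This is stochastic domination of unnormalised measures. It follows from
coefficientwise domination, and it is preserved by sums and products of
non-negative series. It implies $f(\lambda)\le g(\lambda)$ for every
$\lambda\ge1$.

\section{The expansion}
\label{sec:expansion}

In this section we derive a renewal equation for~$X$. It is a version of the
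lace expansion of Brydges and Spencer~\cite{BS85} and Hara and
Slade~\cite{HS90a,HS90b}. We cut a cluster along its pivotal edges, and remove
by a telescoping sum the influence of the part already explored. All
identities in this section are between formal power series, in which each
coefficient is a finite sum.

Let $e(S,B)$ be the number of lattice edges between $S$ and the sites of~$B$,
and put
\[
  U(S,B)=\one\{S\cap B=\varnothing\}\,(1-p)^{-e(S,B)},\qquad
  U(S,\varnothing)=1 .
\]
Then $U(S,B)$ is a product over the sites of~$B$, and $w^S(B)=w(B)U(S,B)$. If
$B_1\ni v$ and $B_2\ni u$ are disjoint animals and $|u-v|=1$, then comparing
open and closed edges gives
\begin{equation}
\label{eq:join}
  w^S\bigl(B_1\cup\{v,u\}\cup B_2\bigr)
  =\alpha D(u-v)\,w^S(B_1)\,w^{S\cup B_1}(B_2).
\end{equation}

Let $u,v\in B$. The bridges of~$B$ that separate $u$ from~$v$ are linearly
ordered. Deleting them leaves a sequence of components, which we call the
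\emph{ribs} from $u$ to~$v$. We write $R$ for the last rib, which
contains~$v$, and $B'$ for the animal left when the sites of~$R$ are deleted.
Both depend on $(u,v)$. By Menger's theorem, $B'=\varnothing$ exactly when $u$
and~$v$ are \emph{doubly connected}, that is, joined by two edge-disjoint
paths. We allow paths of length zero.

\begin{lemma}[Telescoping along ribs]
\label{lem:telescope}
For any functions $\Phi(B)$ and $F(B,x)$,
\begin{multline*}
  \sum_{B\ni u}\sum_{x\in B}w^S(B)\,[\Phi(B)-\Phi(\varnothing)]\,F(B,x)\\
  =\sum_{B\ni u}\sum_{v\in B}w^S(B)\,[\Phi(B)-\Phi(B')]\,Y^S_F(B,v),
\end{multline*}
where
\[
  Y^S_F(B,v)=F(B,v)+\alpha\sum_{u'}D(u'-v)\sum_{B_2\ni u'}w^{S\cup B}(B_2)
  \sum_{x\in B_2}F\bigl(B\cup\{v,u'\}\cup B_2,x\bigr).
\]
\end{lemma}

\begin{proof}
Let $R_0,\dots,R_m$ be the ribs of~$B$ from $u$ to~$x$. Let $B^{(i)}$ consist
of $R_0,\dots,R_i$ and the bridges between them, with $B^{(-1)}=\varnothing$.
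Let $v_i\in R_i$ be the starting point of the next bridge, with $v_m=x$.
Relative to $(u,v_i)$ we have $(B^{(i)})'=B^{(i-1)}$. Write
\[
  \Phi(B)-\Phi(\varnothing)=\sum_{i=0}^m[\Phi(B^{(i)})-\Phi(B^{(i-1)})].
\]
Specifying $(B,x,i)$ amounts to specifying an arbitrary pair $(B^{(i)},v_i)$
and a continuation. The continuation is empty if $i=m$. Otherwise it consists
of an edge $\{v_i,u'\}$, an animal $B_2\ni u'$ disjoint from $B^{(i)}$, and a
site $x\in B_2$. By \eqref{eq:join}, the sum over continuations equals
$Y_F^S(B^{(i)},v_i)$.
\end{proof}

If $F$ is the indicator that the marked site equals~$x$, then
$Y^S_F(B,v)=\bar G^{S\cup B}(v,x)$. For a function $f$ of an animal and one of
its sites, define
\begin{equation}
\label{eq:T}
  (Tf)(S,v)=\alpha\sum_uD(u-v)\sum_{B\ni u}\sum_{v'\in B}
  w(B)\,[U(S,B)-U(S,B')]\,f(B,v'),
\end{equation}
where $B'$ is taken relative to $(u,v')$. Let $|T|$ be the same operator with
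the bracket replaced by its absolute value.

Apply Lemma~\ref{lem:telescope} with no deleted sites and with
$\Phi=U(S,\cdot)$. This shows that $f(S,v)=\bar G^S(v,x)$ satisfies
$f(S,v)=\bar G(x-v)+(Tf)(S,v)$. Each application of~$T$ raises the degree
in~$z$, so we may iterate without a remainder. With $1_y(B,v)=\delta(v-y)$, we
obtain
\[
  \bar G^S(v,x)=\sum_y\sum_{N\ge0}(T^N1_y)(S,v)\,\bar G(x-y).
\]
Summing over~$x$ gives
\begin{equation}
\label{eq:H}
  \sum_x\bar G^S(v,x)=H(S,v)\,X,\qquad H=\sum_{N\ge0}T^N1 .
\end{equation}
Next, apply Lemma~\ref{lem:telescope} with $\Phi(\varnothing)=0$ and $\Phi=1$
otherwise. This gives $G=\Pi*\bar G$, where $\Pi=\sum_{N\ge0}\Pi^{(N)}$ and
\[
  \Pi^{(N)}(y)=\sum_{B\ni0}\sum_{v\in B}w(B)\,\one\{B'=\varnothing\}\,
  (T^N1_y)(B,v).
\]
With $Z=\alpha D*\Pi$ and $K=\sum_yZ(y)$, we conclude that
\begin{equation}
\label{eq:renewal}
  G=\Pi*\bar G,\qquad \bar G=\delta+Z*\bar G,\qquad X=\frac1{1-K}.
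\end{equation}

\section{Bounds on the expansion}
\label{sec:bounds}

We now show that the expansion converges absolutely at $z=\lambda_c$. Three
observations keep the argument short. The tree-graph inequalities of Aizenman
and Newman~\cite{AN84} remain valid when $z>1$, in spite of the attraction.
Every diagram we need has boundedly many lines, so in high dimensions it can
be estimated by H\"older's inequality. Finally, one Hilbert--Schmidt bound
controls all powers of~$T$.

\subsection{Diagrams}

Let $\Gamma$ be a connected multigraph with at least one edge, whose
vertices~$i$ are placed at sites~$x_i$. We call its edges \emph{lines}. An
animal \emph{realises}~$\Gamma$ if it contains edge-disjoint paths, one for
each line~$ij$, joining $x_i$ to~$x_j$.

\begin{lemma}[Weighted BK inequality]
\label{lem:BK}
For every finite~$S$,
\begin{equation}
\label{eq:BK}
  \sum_{B\text{ realises }\Gamma}w^S(B)\preceq\prod_{ij}G(x_j-x_i).
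\end{equation}
Moreover,
\begin{equation}
\label{eq:step}
  G(x)\preceq\alpha G(0)\,(D*G)(x)\qquad\text{for }x\ne0,
\end{equation}
and $G(0)\le e^{\alpha G(0)}$ at every $z=\lambda\in[1,\lambda_c)$.
\end{lemma}

\begin{proof}
We use the following form of the BK inequality~\cite{BK85}. Let $\mathcal E$
be an increasing set of $m$-tuples of configurations, witnessed by finitely
many edges. Then the probability that the open edges contain disjoint sets
$\omega_1,\dots,\omega_m$ with $(\omega_1,\dots,\omega_m)\in\mathcal E$ is at
most $\Prob^{\otimes m}(\mathcal E)$. To see this in finite volume, replace
the edges one at a time by $m$ independent copies, where the $i$th copy may be
used only in~$\omega_i$. Condition on all other edges. If the edge is needed,
then it suffices to give it to one particular~$\omega_i$, and the $i$th copy
is open with the same probability~$p$. So no replacement decreases the
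probability. The infinite-volume statement follows by monotone limits.

Now let $B$ realise~$\Gamma$. Starting from the paths, distribute the other
edges of~$B$ one at a time. This produces edge-disjoint connected
subgraphs~$B_e$, one for each line~$e$, whose union is~$B$. The union of their
spanning trees is connected and spans~$B$, so
$|B|-1\le\sum_e(|B_e|-1)$. Take for $\mathcal E$ the event that the endpoints
of each line~$e$ are connected in~$\omega_e$, and that the corresponding
clusters $C_e$ satisfy $\sum_e(|C_e|-1)\ge n$. This gives \eqref{eq:BK}.

For \eqref{eq:step}, let $\{0,y\}$ be the first edge of a self-avoiding path
from $0$ to~$x$. Split~$B$ into this edge, a connected subgraph containing~$0$
and a connected subgraph containing $y$ and~$x$. The same argument bounds the
contribution of~$y$ by $pz\,G(0)G(x-y)$.

Finally, explore in turn the clusters of those neighbours of~$0$ which are
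joined to it by an open edge, each time avoiding $0$ and the sites already
found. Each of these clusters is stochastically smaller than~$C$. Hence
$G(0)\le(1+p\lambda G(0))^{2d}\le e^{\alpha G(0)}$.
\end{proof}

Suppose that $B$ realises $\Gamma$ and $b\in B$. Follow a shortest path
in~$B$ from $b$ to the paths that realise~$\Gamma$. We see that $B$ realises a
graph obtained by subdividing a line of~$\Gamma$ and joining the new vertex
to~$b$. We call this \emph{grafting}~$b$. If $b$ is summed over, the line
ending at~$b$ contributes a factor~$\chi$. For example,
\begin{equation}
\label{eq:three}
  \sum_{B\ni u,s}w^S(B)\,|B|\preceq\chi\,(G*G)(s-u).
\end{equation}

A \emph{diagram} is a connected multigraph in which each line~$e$ carries a
symmetric function $f_e\in\ell^1(\Z^d)$. The weight of a placement of the
vertices is the product of the $f_e$, evaluated at the displacements along the
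lines.

\begin{lemma}[H\"older bound]
\label{lem:holder}
Consider a diagram with at most $12$ lines and $j\ge0$ distinguished pairs of
vertices. Suppose that every line lies on a cycle once these pairs are added
as extra edges. Let $F(y_1,\dots,y_j)$ be the total weight of the placements,
up to translation, in which the displacements across the pairs are
$y_1,\dots,y_j$. Then
\[
  \|F\|_{\ell^2}\le\prod_e\|\hat f_e\|_{24}.
\]
\end{lemma}

\begin{proof}
Choose a spanning tree of the diagram. Write each $f_e$ off the tree as a
Fourier integral, and take the Fourier transform in $y_1,\dots,y_j$. This
assigns a momentum to every line off the tree and to every extra edge. Summing
over the displacements along the tree, we find that $\hat F$ is the integral
of $\prod_e\hat f_e(k_e)$ over the momenta of the lines off the tree.

For a line~$e$ of the tree, $k_e$ is the signed sum of the momenta that cross
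the cut defined by~$e$. This sum is non-empty, because $e$ lies on a cycle.
So if all momenta are independent and uniform on the torus, then every $k_e$
is uniform. The claim follows from Plancherel's identity and the inequalities
of Jensen and H\"older.
\end{proof}

\subsection{One step of the expansion}

Put $\epsilon=d^{-1/24}$. Since $|\hat D|\le1$ and $\|\hat D\|_2^2=1/(2d)$, we
have $\|\hat D\|_{24}\le\epsilon$. Given $L\ge2$ and
$z=\lambda\in[1,\lambda_c)$, we shall work under the hypothesis
\begin{equation}
\label{eq:hyp}
  \alpha G(0)\le2,\qquad \|\hat G\|_{24}\le L,\qquad
  \bigl\|\widehat{|x|^2G}\bigr\|_{24}\le L .
\end{equation}
It implies $1\le G(0)\le e^2$ and $2dp\le\alpha\le2$. The constants in
$O_L(\cdot)$ below depend on~$L$ only.

Let $J=\delta+2dpD$. Distinguishing whether or not $B$ meets~$S$, and using
$1-(1-p)^m\le pm$, we get
\begin{equation}
\label{eq:link}
  |U(S,B)-1|\le[1+U(S,B)]\sum_{a\in S}\sum_{s\in B}J(a-s).
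\end{equation}

\begin{lemma}[One step]
\label{lem:onestep}
There are kernels $\tau$, $\tau^\circ$, $\tau^\bullet$ on $\Z^d\times\Z^d$,
with values in the non-negative power series, such that for every finite~$S$,
\begin{equation}
\label{eq:tau}
  \sum_{B\ni0}\sum_{v\in B}w(B)\,[U(S,B')+U(S,B)]\,
  \one\{s\in R,\ v+y\in B\}\preceq\tau(s,y).
\end{equation}
If a factor $|v|^2$ or $|B|$ is inserted on the left, the bound becomes
$\tau^\circ(s,y)$ or $\chi\,\tau^\bullet(s,y)$, respectively.

Let $t=\alpha D*J*\tau$, where the convolution acts on the first variable, and
define $t^\circ$ and $t^\bullet$ likewise. Under \eqref{eq:hyp}, the
Hilbert--Schmidt norms of $\tau,\tau^\circ,\tau^\bullet$ at $z=\lambda$ are
$O_L(1)$, and those of $t,t^\circ,t^\bullet$ are $O_L(\epsilon)$.
\end{lemma}

\begin{proof}
Suppose first that $B'\ne\varnothing$, and let $\{v',u'\}$ be the bridge from
$B'$ to~$R$. By \eqref{eq:join},
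\[
  w(B)[U(S,B')+U(S,B)]
  =\alpha D(u'-v')\,w^S(B')\,\bigl[w^{B'}(R)+w^{S\cup B'}(R)\bigr].
\]
The animal $B'$ realises a line from $0$ to~$v'$. In~$R$ the sites $u'$
and~$v$ are doubly connected, and $s$ is joined to some site~$s'$ on one of
the two paths. Hence $R$ realises a triangle $u'vs'$ together with a line from
$s'$ to~$s$. Graft $b=v+y$ onto whichever of $B'$ and~$R$ contains it. Apply
\eqref{eq:BK} first to the sum over~$R$, with $B'$ fixed, and then to the sum
over~$B'$. If $B'=\varnothing$, the first two lines are absent and $u'=0$.

This gives \eqref{eq:tau}, where $\tau$ is the sum of a bounded number of
diagrams. Each has at most $8$ lines, which carry $G$ or $\alpha D$, and the
distinguished pairs are $(0,s)$ and $(v,b)$. Every line lies on the triangle,
on a path from $0$ to~$s$, or on a path from $v$ to~$b$. So
Lemma~\ref{lem:holder} applies.

For the factor $|v|^2$, use the Cauchy--Schwarz inequality to bound it by $8$
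times the sum of the squared displacements along the lines. One line then
carries $|x|^2G$, or $|x|^2\alpha D=\alpha D$. For the factor $|B|$, graft one
more site and sum over it. This gives a factor~$\chi$ and leaves one line
subdivided.

The diagrams for $t,t^\circ,t^\bullet$ have two more lines, $\alpha D$ at~$0$
and $J$ at~$s$, and the first pair is moved to their free ends. There are then
at most $11$ lines. Since $|\hat J|\le3$ and
$\|\alpha\hat D\|_{24}\le2\epsilon$, all the norm bounds follow from
Lemma~\ref{lem:holder}.
\end{proof}

Suppose that $|f|(B,v)\preceq\sum_{b\in B}\kappa(b-v)$ for some
function~$\kappa$. For $f=1$ we may take $\kappa=\delta$. Write
$U(S,B)-U(S,B')=U(S,B')[U(S,R)-1]$ and apply \eqref{eq:link} to~$R$. By
\eqref{eq:tau} and induction on~$N$,
\begin{equation}
\label{eq:TN}
  (|T|^N|f|)(S,v)\preceq\sum_{a\in S}(t^N\kappa)(a-v)\qquad(N\ge1),
\end{equation}
where $t^N$ is the $N$th power of the operator with kernel~$t$. One more
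application of \eqref{eq:tau} gives, for $N\ge0$,
\begin{equation}
\label{eq:chain}
  \sum_{B\ni0}\sum_{v\in B}w(B)\,\one\{s\in R\}\,(|T|^N|f|)(B,v)
  \preceq(\tau t^N\kappa)(s).
\end{equation}
The left side is a sum over sequences $(u_i,B_i,v_i)_{i=0}^N$ with $u_0=0$ and
$|u_i-v_{i-1}|=1$. Inserting a factor $|v_i-u_i|^2$ replaces the $i$th kernel
on the right by its ${}^\circ$-version. Inserting a factor $|B_i|$ replaces it
by $\chi$ times its ${}^\bullet$-version. Apart from the contribution of~$f$,
the degree of a term in~$z$ is $\sum_i|B_i|-1$.

\begin{lemma}[Bounds on $\Pi$]
\label{lem:Pi}
Let $\Pi_*=\Pi-G(0)\delta$. If \eqref{eq:hyp} holds and $d$ is large enough in
terms of~$L$, then at $z=\lambda$,
\begin{equation}
\label{eq:Pi}
  \sum_y(1+|y|^2)\,|\Pi_*|(y)=O_L(\epsilon),\qquad
  \sum_y\partial|\Pi_*|(y)=O_L(\epsilon)\,\chi .
\end{equation}
\end{lemma}

\begin{proof}
For $N\ge1$, use \eqref{eq:chain} with $s=0$ and $\kappa=\delta$, noting that
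$B'=\varnothing$ implies $0\in R$. Since
$|v_N|^2\le(2N+1)\bigl(N+\sum_i|v_i-u_i|^2\bigr)$, the contributions of
$\Pi^{(N)}$ to the two sums are at most $N^2O_L(\epsilon)^N$ and
$N\,O_L(\epsilon)^N\chi$.

For $N=0$ we have $\Pi^{(0)}(0)=G(0)$. For $y\ne0$, \eqref{eq:BK} and grafting
give
\[
  \Pi^{(0)}(y)\preceq G(y)^2,\qquad
  \partial\Pi^{(0)}(y)\preceq2\chi\,G(y)\,(G*G)(y).
\]
Bound one factor $G(y)$ by \eqref{eq:step}. The sums over~$y$ then become
cycles containing a line $\alpha D$. By Lemma~\ref{lem:holder} with $j=0$,
they are $O_L(\epsilon)$.
\end{proof}

\subsection{Convergence at the singularity}

We remove the hypothesis by the usual continuity argument
(see~\cite{Slade06}).

\begin{proposition}
\label{prop:boot}
There are absolute constants $L$ and~$d_0$ such that \eqref{eq:hyp} holds
whenever $d\ge d_0$, $p<p_c$ and $1\le\lambda<\lambda_c$.
\end{proposition}

\begin{proof}
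Assume \eqref{eq:hyp}, and let $d$ be so large in terms of~$L$ that the first
sum in \eqref{eq:Pi} is at most $1/100$. We derive better bounds, with
constants that do not depend on~$L$.

The identities \eqref{eq:renewal} converge absolutely at $z=\lambda$, so
$\hat G=\hat\Pi/(1-\hat Z)$ and $K=1-1/X\in[0,1)$. In particular,
$\alpha G(0)\le K+2/100<1.1$.

Let $f$ be invariant under the lattice symmetries, and put
$m(f)=\sum_x|x|^2|f(x)|$. Then $\sum_x|f(x)|(k\cdot x)^2=m(f)|k|^2/d$. Also,
$1-\hat D(k)\ge2|k|^2/(\pi^2d)$. With the Cauchy--Schwarz inequality, these
facts give
\[
  |\hat f(0)-\hat f|\le\tfrac{\pi^2}4m(f)(1-\hat D),\quad
  |\nabla\hat f|^2\le\tfrac{\pi^2}2m(f)^2(1-\hat D),\quad
  |\nabla^2\hat f|\le m(f),
\]
where $\nabla^2$ is the Laplacian. Since $1-K\hat D\ge\frac12(1-\hat D)$, it
follows that
\[
  1-\hat Z=1-K\hat D+\alpha\hat D\,[\hat\Pi(0)-\hat\Pi]\ge\tfrac13(1-\hat D).
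\]
Furthermore,
\[
  \nabla^2\hat G=\frac{\nabla^2\hat\Pi}{1-\hat Z}
  +\frac{2\nabla\hat\Pi\cdot\nabla\hat Z+\hat\Pi\,\nabla^2\hat Z}{(1-\hat Z)^2}
  +\frac{2\hat\Pi\,|\nabla\hat Z|^2}{(1-\hat Z)^3},
\]
and $\hat\Pi$, $m(\Pi)$ and $m(Z)$ are bounded by absolute constants. Hence
$|\hat G|+|\nabla^2\hat G|$ is at most an absolute constant times
$(1-\hat D)^{-2}$.

For $d\ge97$, the function $1-\hat D$ is the average of its $97$-dimensional
version over all choices of $97$ coordinates. By Jensen's inequality, the
integral of $(1-\hat D)^{-48}$ is at most its value in dimension~$97$, which
is finite. So the two norms in \eqref{eq:hyp} are at most an absolute constant
$L_0\ge1$. Choose $L=2L_0$, and then choose~$d_0$.

Now raise the edge density from $0$ to~$p$ with $\lambda=1$, and after that
raise~$\lambda$ towards~$\lambda_c$. The three quantities in \eqref{eq:hyp}
are continuous along this path, because the weighted cluster size has an
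exponential tail, locally uniformly. They start at $0$, $1$ and~$0$. Whenever
they satisfy \eqref{eq:hyp}, they are at most $1.1$, $L/2$ and~$L/2$.
Therefore they never leave the region \eqref{eq:hyp}.
\end{proof}

From now on $d\ge d_0$, where we enlarge $d_0$ by an absolute amount when
necessary. By monotone convergence, the norm bounds of
Lemma~\ref{lem:onestep}, the first bound in \eqref{eq:Pi}, and the bound
$G*G\in\ell^2$ all hold at $z=\lambda_c$. By \eqref{eq:TN}, each series
$H(S,v)$ converges absolutely there.

We also have
\begin{equation}
\label{eq:diverge}
  X(\lambda_c)=\infty,\qquad K(\lambda_c)=1 .
\end{equation}
Indeed, as in~\cite{AN84}, repeated grafting gives
$\sum_{B\ni0}w(B)|B|^k\preceq2^kk!\,\chi^{2k-1}$ for $k\ge1$. If
$\chi(\lambda_c)$ were finite, then $\sum_nc_n\lambda_c^ne^{hn}$ would
converge for small $h>0$, contrary to \eqref{eq:mu}.

Finally, we record the information on individual coefficients that is carried
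by the order~$\preceq$.

\begin{definition}[Tame series]
A power series~$f$ is \emph{tame} if $|f|(\lambda_c)<\infty$ and
$\partial|f|\preceq\chi g$ for some non-negative series~$g$ with
$g(\lambda_c)<\infty$.
\end{definition}

Polynomials are tame, and so are sums and products of tame series. A
series~$f$ is also tame if $|f|$ is coefficientwise at most a non-negative
tame series.

\begin{lemma}
\label{lem:tame}
Suppose that
\[
  |f|(B,v)\preceq\sum_{b\in B}\kappa(b-v),\qquad
  \partial|f|(B,v)\preceq\chi\sum_{b\in B}\kappa^\bullet(b-v),
\]
where $\kappa$ and $\kappa^\bullet$ belong to $\ell^2$ at $z=\lambda_c$. Then,
for each~$s$, the sum over $N\ge0$ of the left side of \eqref{eq:chain} is
tame. In particular, $K$ is tame.
\end{lemma}

\begin{proof}
Apply $\partial$ to the left side of \eqref{eq:chain}. The result is dominated
by $\chi$ times a sum of $N+2$ copies of $(\tau t^N\kappa)(s)$, in each of
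which one factor is replaced by its ${}^\bullet$-version. At $z=\lambda_c$,
these terms and $(\tau t^N\kappa)(s)$ itself decay geometrically in~$N$. For
$K$, take $f=1$ and $s=0$.
\end{proof}

\section{Proof of the cluster-size theorem}
\label{sec:size}

The proof has two parts. We first find the behaviour of~$X$ as $z$ increases
to $\lambda_c$ along the real axis, by splitting a cluster with three marked
sites into a centre and three arms. We then pass to individual coefficients.
The second part needs care. Equation \eqref{eq:renewal} is a renewal equation
of index~$1/2$, and at this index regular variation alone does not give
pointwise asymptotics, even for positive kernels (see~\cite{GL62}). Tameness
supplies the missing estimate.

\subsection{Asymptotics on the real axis}

\begin{proposition}
\label{prop:real}
As $z=\lambda\uparrow\lambda_c$, the ratio $\partial X/X^3$ converges to a
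limit $V=1+O(\epsilon)$, where the error bound is uniform in~$p$.
Consequently,
\begin{equation}
\label{eq:real}
  X(\lambda_ce^{-h})\sim(2Vh)^{-1/2}\qquad\text{as }h\downarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
Consider a family $f=(f_\lambda)_{1\le\lambda<\lambda_c}$ of $[0,1]$-valued
functions of a finite set of sites. Call it \emph{regular} if
\begin{enumerate}
\item[(i)] $f_\lambda(S)$ converges as $\lambda\uparrow\lambda_c$, for
every~$S$;
\item[(ii)] $|f_\lambda(S\cup S')-f_\lambda(S)|\le\sum_{a\in S'}\kappa(a)$ for
all $S,S'$, where $\kappa\in\ell^2$ is non-negative and does not depend
on~$\lambda$.
\end{enumerate}
Define the operation of attaching an arm at~$v$ by
\[
  (\Arm_vf)(S)=\frac1X\Bigl[f(S)+\alpha\sum_uD(u-v)\sum_{B\ni u}
  w^S(B)\,|B|\,f(S\cup B)\Bigr],
\]
with everything evaluated at $z=\lambda$. We claim that $\Arm_vf$ is regular
whenever $f$ is.

By \eqref{eq:H} and \eqref{eq:BK}, we have $(\Arm_v1)(S)=H(S,v)\in[0,1]$.
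Hence $\Arm_vf$ takes values in $[0,1]$.

For (ii), we may assume that $S'$ is disjoint from~$S$. Then
$w^{S\cup S'}(B)=w^S(B)U(S',B)$. By \eqref{eq:link}, \eqref{eq:three} and
$\alpha\chi\le X$, the function $\Arm_vf$ satisfies (ii) with $\kappa(a)$
replaced by
\[
  \kappa(a)+2(D*G*G*J)(a-v),
\]
where $G$ is evaluated at~$\lambda_c$. This function is in~$\ell^2$.

For (i), Lemma~\ref{lem:telescope} with $\Phi(B)=f(S\cup B)$ and $F=1$ gives
\begin{multline*}
  (\Arm_vf)(S)=f(S)H(S,v)\\
  +\alpha\sum_uD(u-v)\sum_{B\ni u}\sum_{v'\in B}w^S(B)\,
  [f(S\cup B)-f(S\cup B')]\,H(S\cup B,v').
\end{multline*}
Each term converges as $\lambda\uparrow\lambda_c$. The inner summand is
bounded in absolute value by $w^S(B)\sum_{s\in R}\kappa(s)$, evaluated
at~$\lambda_c$. By \eqref{eq:tau} with $y=0$, the sum of these bounds over $B$
and~$v'$ is at most $\sum_s\tau(s-u,0)\kappa(s)<\infty$. Dominated convergence
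now proves the claim.

By \eqref{eq:X}, $\partial X=\alpha\sum_{B\ni0}w(B)|B|^2$. This is $\alpha$
times the total weight, up to translation, of animals with three marked sites
$x_1,x_2,x_3$. The classes of mutually doubly connected sites of an animal,
joined by its bridges, form a tree. Consider the median of the classes of
$x_1,x_2,x_3$ in this tree. If $x_i$ lies in the median class, put $v_i=x_i$.
Otherwise let $\{v_i,u_i\}$ be the first bridge on the way from the median
class to~$x_i$, and detach the arm beyond it. These bridges are distinct.

What remains is an animal $B_0$ in which $v_1,v_2,v_3$ are doubly connected to
each other. Conversely, every such $B_0$ and every choice of disjoint arms
arises exactly once. Translating $v_1$ to the origin and using
\eqref{eq:join}, we find
\begin{equation}
\label{eq:arms}
  \frac{\partial X}{X^3}
  =\alpha\sum_{B_0,v_2,v_3}w(B_0)\,(\Arm_0\Arm_{v_2}\Arm_{v_3}1)(B_0).
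\end{equation}
The last factor lies in $[0,1]$, and it converges by the claim.

It remains to check that $\sum_{B_0,v_2,v_3}w(B_0)$ is finite at~$\lambda_c$.
Take two edge-disjoint paths from $0$ to~$v_2$. Take also two edge-disjoint
paths from $v_3$ to~$0$, and stop them when they first meet the former paths.
This shows that $B_0$ realises a bridgeless graph with six lines. By
Lemmas~\ref{lem:BK} and~\ref{lem:holder}, the sum is bounded uniformly in
$\lambda<\lambda_c$. Hence \eqref{eq:arms} converges to some~$V$.

To estimate $V$, note that $\partial X/X^3=\partial K/X$ and
$K=\alpha G(0)+\alpha\sum_y\Pi_*(y)$. We have
$\partial(\alpha G(0))=\alpha\chi=X-1$. By \eqref{eq:Pi}, applying $\partial$
to the second term gives $O(\epsilon)\alpha\chi=O(\epsilon)X$. Since
$X\to\infty$, we get $V=1+O(\epsilon)$, and in particular $V>0$. Finally,
$\partial(X^{-2})\to-2V$, and integration gives \eqref{eq:real}.
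\end{proof}

\subsection{Extraction of coefficients}

For a series~$f$, write $\tilde f(\zeta)=f(\lambda_c\zeta)$, with coefficients
$\tilde f_n=f_n\lambda_c^n$. Let $r_n$ be the coefficients of~$\tilde X$, with
$r_n=0$ for $n<0$. By \eqref{eq:X},
\begin{equation}
\label{eq:rn}
  r_n=\frac{2dp}{1-p}\,n\,c_n\,\mu^{-n}\qquad(n\ge1).
\end{equation}

Let $f$ be tame. Then $n|f_n|\le\sum_{i\ge0}(\chi g)_{n+i}$. Multiply by
$\lambda_c^n$ and use $\chi=(X-1)/\alpha$. This gives
\begin{equation}
\label{eq:major}
  n|\tilde f_n|\le\sum_{j\in\Z}\nu_j\,r_{n-j},\qquad\text{where}\quad
  \sum_{j\in\Z}\nu_j\zeta^j=\frac{\tilde g(\zeta)}{\alpha(\lambda_c)(\zeta-\mu)}
  \quad(\mu<|\zeta|\le1).
\end{equation}
The $\nu_j$ are non-negative, and the last function is bounded on
$\sqrt\mu\le|\zeta|\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:size}]
We first prove that
\begin{equation}
\label{eq:disc}
  |\tilde X(\zeta)|=O\bigl(|1-\zeta|^{-1/2}\bigr)\qquad\text{on }|\zeta|<1 .
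\end{equation}
Constants may now depend on $d$ and~$p$. By \eqref{eq:major} and
\eqref{eq:real},
\[
  \sum_{n\le N}n|\tilde K_n|\le e\sum_nn|\tilde K_n|e^{-n/N}
  =O\bigl(\tilde X(e^{-1/N})\bigr)=O(\sqrt N).
\]
Summing over dyadic blocks, we obtain, on the closed unit disc,
\begin{equation}
\label{eq:holderK}
  |\tilde K(\zeta)-\tilde K(\zeta')|
  \le\sum_n|\tilde K_n|\min\{2,n|\zeta-\zeta'|\}
  =O\bigl(|\zeta-\zeta'|^{1/2}\bigr).
\end{equation}

For real $N\ge1$, let $\phi_N(s)=\sqrt N\,[1-\tilde K(e^{-s/N})]$ on the
half-plane $\operatorname{Re}s\ge0$. These functions vanish at~$0$, are
equicontinuous by \eqref{eq:holderK}, and are analytic in the open half-plane.
On the positive axis they converge to $\sqrt{2Vs}$, by \eqref{eq:real}. The
Arzel\`a--Ascoli theorem and the identity theorem now give
\begin{equation}
\label{eq:phi}
  \phi_N(s)\to\sqrt{2Vs}\quad
  \text{locally uniformly on }\operatorname{Re}s\ge0 .
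\end{equation}
Taking $|s|=1$ proves \eqref{eq:disc} near $\zeta=1$.

For the rest of the disc, it suffices to show that the continuous function
$1-\tilde K$ has no zero other than~$1$. It has none in the open disc, where
$(1-\tilde K)\tilde X=1$. Suppose that $\tilde K(\zeta_0)=1$ with
$|\zeta_0|=1$. By \eqref{eq:holderK}, $(1-h)^{1/2}|\tilde X(h\zeta_0)|$ stays
bounded away from~$0$ as $h\uparrow1$. On the other hand, the ratio limit
theorem \eqref{eq:ratio} says that $r_n-r_{n-1}=o(r_n)$. Hence
\[
  (1-h\zeta_0)\tilde X(h\zeta_0)=\sum_n(r_n-r_{n-1})(h\zeta_0)^n
  =o\bigl(\tilde X(h)\bigr)=o\bigl((1-h)^{-1/2}\bigr).
\]
This forces $\zeta_0=1$, and \eqref{eq:disc} follows.

Now put $s=1+iy$ and $\zeta=e^{-s/n}$. Cauchy's formula reads
\begin{equation}
\label{eq:cauchy}
  \sqrt n\,r_n=\frac1{2\pi}\int_{-\pi n}^{\pi n}
  n^{-3/2}\,(\partial\tilde X)(\zeta)\,e^s\,dy .
\end{equation}
By \eqref{eq:phi}, $n^{-1/2}\tilde X(e^{-s/n})\to(2Vs)^{-1/2}$ locally
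uniformly in the open half-plane. We may differentiate this limit. So the
integrand in \eqref{eq:cauchy} converges to
$\frac12(2V)^{-1/2}s^{-3/2}e^s$, uniformly for $y$ in bounded sets.

To control large~$|y|$, we use
$\partial\tilde X=\tilde X^2\,\partial\tilde K$. The $L^4$ norm of a Fourier
series does not decrease when its coefficients are replaced by non-negative
majorants, as one sees by applying Parseval's identity to its square. By
\eqref{eq:disc}, $|\tilde X(\zeta)|=O(\sqrt{n/|s|})$. Therefore
\eqref{eq:major} gives
\[
  \int_{-\pi n}^{\pi n}|\partial\tilde K(\zeta)|^4\,dy
  =O\Bigl(\int_{-\pi n}^{\pi n}|\tilde X(\zeta)|^4\,dy\Bigr)=O(n^2).
\]
By H\"older's inequality with exponents $4$ and~$4/3$, the contribution of
$|y|>y_0$ to \eqref{eq:cauchy} is
\[
  O\Bigl(n^{-3/2}\cdot n^{1/2}\cdot\bigl(n^{4/3}y_0^{-1/3}\bigr)^{3/4}\Bigr)
  =O\bigl(y_0^{-1/4}\bigr),
\]
uniformly in~$n$. Let $n\to\infty$ and then $y_0\to\infty$. Since
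$\frac1{2\pi}\int_{\mathbb R}s^{-3/2}e^s\,dy=1/\Gamma(3/2)$, we obtain
\begin{equation}
\label{eq:rasymp}
  r_n\sim(2\pi Vn)^{-1/2}.
\end{equation}
By \eqref{eq:rn}, this is the first statement in \eqref{eq:main}, with
\[
  A_p=\frac{1-p}{2dp\sqrt{2\pi V}} .
\]

For the second statement, let
$M=\sum_x|x|^2Z(x)=K+\alpha\sum_y|y|^2\Pi(y)$. By \eqref{eq:Pi}, this series
converges absolutely at~$\lambda_c$, and $M(\lambda_c)=1+O(\epsilon)$. Taking
second moments in \eqref{eq:renewal} gives
\[
  MX^2=\sum_x|x|^2\bar G(x)=\alpha\chi+\alpha\sum_x|x|^2G(x).
\]
By \eqref{eq:rasymp}, the coefficients of $\tilde X^2$ converge to $1/(2V)$.
Comparing coefficients, we find
\[
  r_n\Bigl(1+\E_n\Bigl[\frac1n\sum_{x\in C}|x|^2\Bigr]\Bigr)
  \to\frac{M(\lambda_c)}{2V}.
\]
So the second statement holds with $\Delta_p=M(\lambda_c)\sqrt{\pi/(2V)}$.

The limits as $d\to\infty$ follow because $p\le1/d$ by \eqref{eq:hyp}, and
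because $V$ and $M(\lambda_c)$ are $1+O(\epsilon)$ uniformly in~$p$.
\end{proof}

\section{Proof of the law of large numbers}
\label{sec:lln}

We estimate the variance of a pattern count by inserting a local function at
each end of the two-point function. The expansion shows that the effects of
the two insertions factorise, up to a tame error.

We first note what tameness gives now that \eqref{eq:rasymp} is available. If
$f$ is tame, then $\tilde f_n=o(1/n)$ by \eqref{eq:major}, because
$\nu\in\ell^1$ and $r_n\to0$. Consequently,
\begin{equation}
\label{eq:transfer}
  \sum_{j=0}^n\tilde f_j\,r_{n-j}=\bigl(f(\lambda_c)+o(1)\bigr)\,r_n .
\end{equation}
Indeed, dominated convergence applies to the terms with $j\le n/2$. The other
terms add up to $o(1/n)\sum_{i\le n}r_i=o(n^{-1/2})$.

\begin{proof}[Proof of Theorem~\ref{thm:lln}]
Given $C$, the edges with no endpoint in~$C$ are independent. Hence the
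conditional variance of~$N_P$ is $O(|C|)$, and
\[
  \E[N_P\mid C]=\sum_{x\in C}F(C,x).
\]
Here $F$ is bounded and translation-invariant, and $F(B,x)$ depends only on
the edges of~$B$ inside $x+\Lambda_\ell$, for some fixed~$\ell$. It suffices
to prove the law of large numbers for sums of such \emph{local} functions.

For local functions $F_1$ and~$F_2$, let
\[
  \Sigma(F_1,F_2)=\sum_{B\ni0}\sum_{x\in B}w(B)\,F_1(B,0)\,F_2(B,x).
\]
This is symmetric in $F_1$ and~$F_2$, by translation invariance. Put
$F(\varnothing,0)=0$, and for a function $f(B,v)$ define
\[
  \langle f\rangle_F=\sum_{B\ni0}\sum_{v\in B}w(B)\,
  [F(B,0)-F(B',0)]\,f(B,v).
\]
The bracket vanishes unless $R$ meets~$\Lambda_\ell$. So
$W_F=\langle H\rangle_F$ is tame, by Lemma~\ref{lem:tame}. Writing
$Y_F=Y_F^\varnothing$, Lemma~\ref{lem:telescope} and \eqref{eq:H} give
\begin{equation}
\label{eq:Sigma}
  \Sigma(F,1)=W_FX,\qquad \Sigma(F,F)=\langle Y_F\rangle_F .
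\end{equation}

We compare $Y_F(B,v)$ with the quantity in which $F$ sees only the arm:
\[
  q(S,v)=\alpha\sum_uD(u-v)\sum_{B_2\ni u}w^S(B_2)\sum_{x\in B_2}F(B_2,x).
\]
Let $\eta(B,v)=Y_F(B,v)-q(B,v)$. Apart from the term $F(B,v)$, only sites~$x$
for which $x+\Lambda_\ell$ meets~$B$ contribute to~$\eta$. By \eqref{eq:BK}
and \eqref{eq:three}, $\eta$ satisfies the hypothesis of
Lemma~\ref{lem:tame}, with $\kappa$ and $\kappa^\bullet$ equal to constant
multiples of
\[
  \delta+\alpha D*G*\one_{\Lambda_\ell}\qquad\text{and}\qquad
  \alpha D*G*G*\one_{\Lambda_\ell}.
\]

By symmetry and \eqref{eq:Sigma}, we have
$q(\varnothing,v)=\alpha\Sigma(1,F)=\alpha W_FX$. Lemma~\ref{lem:telescope}
with $\Phi=U(S,\cdot)$ gives $q(S,v)=q(\varnothing,v)+(TY_F)(S,v)$. Hence
$Y_F=\alpha W_FX+\eta+TY_F$. Iterating, we get
\[
  Y_F=\alpha W_FX\,H+\sum_{N\ge0}T^N\eta,
\]
and therefore
\begin{equation}
\label{eq:factor}
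  \Sigma(F,F)=\alpha W_F^2\,X+\Bigl\langle\sum_{N\ge0}T^N\eta\Bigr\rangle_F .
\end{equation}
The last term is tame, by Lemma~\ref{lem:tame}.

The series $W_F$ is linear in~$F$, and $\alpha W_1=K$ equals $1$
at~$\lambda_c$. Let $\rho$ be the value of $\alpha W_F$ at~$\lambda_c$, and
replace $F$ by $F-\rho$. Then $W_F(\lambda_c)=0$. By \eqref{eq:transfer} and
\eqref{eq:factor}, the coefficient of $z^{n-1}$ in $\Sigma(F,F)$ is
$o(n^{-1/2}\mu^n)$. By translation invariance, this coefficient equals
\[
  \frac{c_n}n\,\E_n\Bigl[\Bigl(\sum_{x\in C}F(C,x)\Bigr)^2\Bigr].
\]
Since $c_n\sim A_pn^{-3/2}\mu^n$, the expectation is $o(n^2)$. This proves the
theorem with $\rho_P=\rho$.
\end{proof}

\section{Proof of the Gumbel law}
\label{sec:gumbel}

As in~\cite{HR06}, we count large clusters by their least sites.

\begin{proof}[Proof of Corollary~\ref{cor:gumbel}]
Both sides are monotone in~$k$, so we may assume that $k=u_n+O(1)$. Then
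$\Prob(|C|>k)=O(n^{-d}\log n)$ by Theorem~\ref{thm:size}. Put
$\ell=\lceil(\log n)^2\rceil$. Let $I_x$ be the indicator that $x$ is the
lexicographically least site of~$C(x)$ and that $k<|C(x)|\le\ell$. By
translation invariance and Theorem~\ref{thm:size},
\[
  \sum_{x\in\Lambda_n}\E I_x=(2n+1)^d\sum_{m=k+1}^\ell\frac{c_m}m
  =b_p\,\mu^{k-u_n}+o(1).
\]

By a union bound, with probability $1-o(1)$ no cluster of size greater
than~$\ell$ meets~$\Lambda_n$, and no cluster of size greater than~$k$ comes
within distance~$\ell$ of the boundary of~$\Lambda_n$. On this event,
$|\Cmax|\le k$ holds exactly when $\sum_{x\in\Lambda_n}I_x=0$.

Each $I_x$ is independent of the family of all $I_y$ with
$\|y-x\|_\infty>3\ell$. The Chen--Stein bound \cite[Theorem~1]{AGG89} then
gives
\[
  \Bigl|\Prob\Bigl(\sum_xI_x=0\Bigr)-e^{-\sum_x\E I_x}\Bigr|
  \le\sum_{\|x-y\|_\infty\le3\ell}
  \bigl(\E I_x\,\E I_y+\one\{x\ne y\}\,\E[I_xI_y]\bigr),
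\]
where all sums are over sites of~$\Lambda_n$. For $x\ne y$, the BK inequality
gives $\E[I_xI_y]\le\Prob(|C|>k)^2$. So the right side is
$O\bigl(n^{-d}\ell^d(\log n)^2\bigr)=o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN84} M.~Aizenman and C.\,M.~Newman. Tree graph inequalities and
critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984),
107--143.

\bibitem{AGG89} R.~Arratia, L.~Goldstein and L.~Gordon. Two moments suffice
for Poisson approximations: the Chen--Stein method. \emph{Ann. Probab.} 17
(1989), 9--25.

\bibitem{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications
to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{BH26} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and
the $k$-point function for high-dimensional percolation. arXiv:2607.22387
(2026).

\bibitem{BS85} D.~Brydges and T.~Spencer. Self-avoiding walk in 5 or more
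dimensions. \emph{Comm. Math. Phys.} 97 (1985), 125--148.

\bibitem{CCF26} M.~Cabezas, D.\,A.~Croydon and A.~Fribergh. Scaling limits of
random walks on critical percolation clusters. arXiv:2612.14042 (2026).

\bibitem{GL62} A.~Garsia and J.~Lamperti. A discrete renewal theorem with
infinite mean. \emph{Comment. Math. Helv.} 37 (1962/63), 221--234.

\bibitem{Grim99} G.~Grimmett. \emph{Percolation}, 2nd edition. Springer, 1999.

\bibitem{HS90a} T.~Hara and G.~Slade. Mean-field critical behaviour for
percolation in high dimensions. \emph{Comm. Math. Phys.} 128 (1990), 333--391.

\bibitem{HS90b} T.~Hara and G.~Slade. On the upper critical dimension of
lattice trees and lattice animals. \emph{J. Stat. Phys.} 59 (1990),
1469--1510.

\bibitem{HS92} T.~Hara and G.~Slade. The number and size of branched polymers
in high dimensions. \emph{J. Stat. Phys.} 67 (1992), 1009--1038.

\bibitem{HS00} T.~Hara and G.~Slade. The scaling limit of the incipient
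infinite cluster in high-dimensional percolation. II. Integrated
super-Brownian excursion. \emph{J. Math. Phys.} 41 (2000), 1244--1293.

\bibitem{HK08} R.~van der Hofstad and W.~Kager. Pattern theorems, ratio limit
theorems and Gumbel maximal clusters for random fields. \emph{J. Stat. Phys.}
130 (2008), 503--522.

\bibitem{HR06} R.~van der Hofstad and F.~Redig. Maximal clusters in
non-critical percolation and related models. \emph{J. Stat. Phys.} 122 (2006),
671--703.

\bibitem{Hut22} T.~Hutchcroft. Slightly supercritical percolation on
non-amenable graphs I: the distribution of finite clusters. \emph{Proc. London
Math. Soc.} 125 (2022), 968--1013.

\bibitem{KS78} H.~Kunz and B.~Souillard. Essential singularity in percolation
problems and asymptotic behavior of cluster size distribution. \emph{J. Stat.
Phys.} 19 (1978), 77--106.

\bibitem{LI79} T.\,C.~Lubensky and J.~Isaacson. Statistics of lattice animals
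and dilute branched polymers. \emph{Phys. Rev. A} 20 (1979), 2130--2146.

\bibitem{Madr99} N.~Madras. A pattern theorem for lattice clusters.
\emph{Ann. Comb.} 3 (1999), 357--384.

\bibitem{PS81} G.~Parisi and N.~Sourlas. Critical behavior of branched
polymers and the Lee--Yang edge singularity. \emph{Phys. Rev. Lett.} 46
(1981), 871--874.

\bibitem{Slade06} G.~Slade. \emph{The Lace Expansion and its Applications}.
Lecture Notes in Mathematics 1879. Springer, 2006.

\end{thebibliography}

\end{document}
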